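\documentclass{article}

\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}{Remark}

\newcommand{\m}{\mathbf{m}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bA}{\bar{\mathcal{A}}}
\newcommand{\bE}{\bar{\mathcal{E}}}
\newcommand{\bH}{\bar{\mathcal{H}}}
\newcommand{\bL}{\bar{\mathcal{L}}}
\newcommand{\bU}{\bar{\mathcal{U}}}
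\newcommand{\bW}{\bar{\mathcal{W}}}
\newcommand{\rv}{\mathrm{v}}
\newcommand{\rf}{\mathrm{f}}
\newcommand{\ro}{\mathrm{o}}
\newcommand{\bo}{\bar{\mathrm{o}}}
\newcommand{\eps}{\varepsilon}

\title{Growth bijections for the Tutte polynomial of planar maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a quadratic recurrence for the sum of the Tutte polynomials of all rooted planar maps with given numbers of vertices and faces. We show that the generating function of the Potts model on planar maps satisfies a differential equation of order at most~$3$, where order~$5$ had been predicted. We also give a combinatorial proof of Tutte's 1982 recurrence for properly coloured triangulations.

These results come from two growth bijections for maps carrying a spanning subgraph. Both rest on a slit-slide-sew operation that is performed in one cluster after another and carries a unit of boundary length across the map.
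\end{abstract}

\section{Introduction}

\subsection{Growth bijections and coloured maps}

A \emph{growth bijection} explains a recurrence by a small surgery on the objects that it counts. The prototype is R\'emy's procedure for binary trees~\cite{Rem85}. For planar maps, the surgery often consists in cutting the map open, shifting one side of the cut by a unit, and gluing again. Such \emph{slit-slide-sew} bijections were developed by Bettinelli~\cite{Bet14,Bet20}. Louf~\cite{Lou19} used a related operation to explain the planar case of the recurrences of Goulden--Jackson~\cite{GJ08} and Carrell--Chapuy~\cite{CC15}. Bettinelli, Fusy and Louf~\cite{BFL24} then carried the method over to two kinds of decorated maps, namely bipolar orientations and Schnyder woods.

Bipolar orientations are counted by a single coefficient of the Tutte polynomial, and one may ask whether the whole polynomial can be treated in this way. The test case is an old one. Let~$h_n$ be the sum of the chromatic polynomials $\chi_\m(q)$ over all rooted planar triangulations~$\m$ with $n\ge3$ vertices, multiple edges being allowed, and set $h_2=q(q-1)$. At the end of a ten-year series of papers, Tutte~\cite{Tut82,Tut84,Tut95} found that, for $n\ge1$,
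\begin{multline}\label{eqtutte}
q\,(n+1)(n+2)\,h_{n+2}=q\,(q-4)(3n-1)(3n-2)\,h_{n+1}\\
+2\sum_{i=1}^{n} i\,(i+1)(3n-3i+1)\,h_{i+1}\,h_{n+2-i}.
\end{multline}
This looks like the trace of a bijection. However, Tutte's proof goes through a functional equation with two catalytic variables and a theory of invariants at special algebraic values of~$q$. Bernardi and Bousquet-M\'elou~\cite{BB11,BB17} extended that method to the Potts model, or equivalently to the Tutte polynomial, on general planar maps and on triangulations. For general maps they obtained a system of nine differential equations in auxiliary series, and they described~\eqref{eqtutte} as ``entirely mysterious''. To our knowledge, it has had neither a combinatorial proof nor a counterpart of comparable simplicity for the full Tutte polynomial. We provide both.

\subsection{Maps with open and closed edges}

\paragraph{Maps.}
All maps are planar and rooted at a corner; loops and multiple edges are allowed. The \emph{root edge} is the edge that follows the root corner along the root face. We include the \emph{vertex map}, which has one corner, and one vertex and one face, both of degree~$0$. The numbers of vertices, faces and edges are denoted by~$v$, $f$ and $e=v+f-2$.

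\paragraph{Configurations.}
A \emph{configuration} is a map~$\m$ with a subset~$S$ of its edges. The edges in~$S$ are \emph{open} and the others are \emph{closed}. A \emph{cluster} is a class of vertices linked by open edges, and a \emph{dual cluster} is a class of faces linked across closed edges. Their numbers~$\kappa$ and~$\bar\kappa$ satisfy $\bar\kappa-\kappa=|S|-v+1$ by Euler's formula. Hence the Tutte polynomial of~$\m$ is given by
\[
T_\m(1+x,1+y)=\sum_{S}x^{\kappa-1}y^{\bar\kappa-1}.
\]
The \emph{weight} of a configuration is $t^{v}s^{f}x^{\kappa-1}y^{\bar\kappa-1}$. The \emph{dual} configuration lives on the dual map, has the same root corner, and its open edges are the duals of the closed edges. Duality thus exchanges $(t,x)$ with $(s,y)$.

\subsection{Enumeration}\label{secenum}

\paragraph{Counting formulas.}
Let $p_{i,j}$ be the sum of $T_\m(1+x,1+y)$ over the maps with~$i$ vertices and~$j$ faces, so that $p_{1,1}=1$ and $p_{i,0}=p_{0,j}=0$. The generating function of configurations is
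\[
P(t,s)=\sum_{i,j\ge1}p_{i,j}\,t^is^j.
\]

\begin{thm}[Recurrence for the Tutte polynomial]\label{thmrec}
For $i,j\ge1$ with $i+j\ge3$, we have
\begin{multline}\label{eqrec}
ij\,p_{i,j}=(2i+2j-5)\Big((x+2)\,j\,p_{i-1,j}+(y+2)\,i\,p_{i,j-1}\Big)\\
+\sum_{\substack{i_1+i_2=i\\ j_1+j_2=j}}(i_1j_2-i_2j_1)\,p_{i_1,j_1}\Big(y\,(i_2+1)\,p_{i_2+1,j_2}-x\,(j_2+1)\,p_{i_2,j_2+1}\Big),
\end{multline}
where the sum runs over nonnegative integers.
\end{thm}

Only maps with fewer edges contribute to the right-hand side, so that~\eqref{eqrec} determines all the~$p_{i,j}$ from~$p_{1,1}$. With $X=1+x$ and $Y=1+y$, it gives for instance
\[
p_{2,1}=X,\qquad p_{2,2}=4XY+X+Y,\qquad p_{3,2}=15X^2Y+7X^2+6XY+X+Y.
\]
By specialization, it counts planar maps carrying a proper $q$-colouring, a nowhere-zero flow, a spanning forest, or an acyclic or strongly connected orientation.

Our second result concerns the dependence on the number of edges. Up to a change of parameters and a monomial factor, the series $P(wz,z)$ is the Potts generating function of planar maps studied in~\cite{BB17}. That paper proves that it is differentially algebraic in~$z$ and predicts that its order is~$5$ in general. It also derives an equation of order~$3$ for the self-dual model, whose random maps are those of~\cite{She16}.

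\begin{thm}[Differential equations]\label{thmode}
Let $x$, $y$, $w$ be indeterminates or complex numbers, with $w\neq0$.
\begin{enumerate}[label=\textit{(\roman*)}]
\item The series $P(wz,z)$ satisfies a nontrivial algebraic differential equation in~$z$ of order at most~$3$.
\item In the self-dual case $y=x$, the series $p(z)=P(z,z)$ satisfies
\begin{equation}\label{eqsd}
\big(1-8(x+2)z\big)\big(z+x(zp'-3p)\big)\,p''=2z-16zp'+6(2-x)\,p+4x(x+2)\,z\,p'^2 .
\end{equation}
\end{enumerate}
\end{thm}

The first item comes with an explicit system: three linear equations express the second derivatives of~$P$ rationally in terms of~$P$ and its first derivatives. The statement of our third result is of course Tutte's, and only its proof is new.

\begin{thm}[Tutte's recurrence]\label{thmtutte}
The polynomials~$h_n$ satisfy~\eqref{eqtutte}.
\end{thm}

\paragraph{Combinatorial identities.}
The three theorems follow from two identities. We write partial derivatives as subscripts. The operator $D=t\partial_t+s\partial_s-2$ multiplies the weight of a configuration by its number of edges. We set
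\[
K=(2D+1)P,\qquad \Delta=y\,P_t-x\,P_s,
\]
and we let~$N$ be the generating function of the configurations that have an open root edge. Equivalently, $N$ counts the configurations with $e\ge1$, with an extra factor $|S|/e$.

\begin{prop}[Growth identities]\label{propid}
We have
\begin{align}
N_t&=P_t\,\Delta+(x+2)\,K,\label{eqA}\\
DN&=tP_t-P+K\,\Delta.\label{eqB}
\end{align}
\end{prop}

\paragraph{Bijective interpretation.}
We prove~\eqref{eqA} and~\eqref{eqB} by bijections, which exist for boundaries of any length (Theorem~\ref{thmbij}). Consider a configuration with a boundary and a marked element, called the target. The target is separated from the boundary by nested clusters and dual clusters. In the outermost cluster, we take one edge from the boundary and hand it over to the face that contains the target. Either this succeeds, and the surplus edge is passed on to the next dual cluster, or the map breaks into two pieces. The breaks produce the quadratic terms: $y\,P_t$ when they occur in a cluster, and $x\,P_s$ when they occur in a dual cluster.

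Each of~\eqref{eqA} and~\eqref{eqB} gives one derivative of~$N$. Eliminating~$N$ yields Theorems~\ref{thmrec} and~\ref{thmode}, and retaining the maps with as many non-parallel edges as possible yields Theorem~\ref{thmtutte}.

\paragraph{Related work.}
When all the edges are open, \eqref{eqA} and~\eqref{eqB} become the two identities proved by Louf~\cite{Lou19}, and combining two such identities into a recurrence follows his plan. The decomposition into nested clusters is that of Borot, Bouttier and Guitter~\cite{BBG12}; they use it to obtain a solution by elliptic functions, as is done in~\cite{GJSZ12} from a matrix model. We explore each cluster by the lazy peeling of Budd~\cite{Bud16}, who also applied it to loop-decorated maps~\cite{Bud18}. Bijections moving a degree from one face to another in undecorated maps appear in~\cite{Bet20}, and the enumerative content of our Lemma~\ref{lemslide} can be read from the slice formulas of~\cite{BG14}. What we add is the passage of such a move through the successive clusters. Finally, for the Ising model on cubic maps, a partial differential equation valid in every genus was derived from the KP hierarchy in~\cite{BCL25}.

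\subsection{Organization of the paper}

Section~\ref{secsss} constructs the bijections. In Section~\ref{secspec}, we specialize them to short boundaries and prove Proposition~\ref{propid} and Theorems~\ref{thmrec} and~\ref{thmode}. Section~\ref{sectri} deals with triangulations, and Section~\ref{secconc} returns to bipolar orientations and other classical cases. Apart from Euler's formula and the relation between the Tutte and chromatic polynomials, the proofs of the three theorems use no earlier result.

\section{Slit-slide-sew bijection}\label{secsss}

In this section, all sets are weighted by monomials in $t,s,x,y$, and weights multiply in a Cartesian product. We write $y\,\cX$ for the set~$\cX$ with its weights multiplied by~$y$, and $2\,\cX$ for two disjoint copies of~$\cX$. The symbol~$\simeq$ stands for an explicit weight-preserving bijection. The \emph{size} of an object is the total degree of its weight in~$t$ and~$s$.

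\subsection{Disks and targets}

\paragraph{Disks.}
A \emph{disk} of \emph{perimeter} $k\ge0$ is a configuration whose root face has degree~$k$ and is incident only to open edges. Its weight is that of the configuration divided by~$s$. In other words, we put a weight~$t$ on each vertex, and weights~$s$, $x$, $y$ on each face, cluster and dual cluster that does not contain the root. A \emph{dual disk} is the dual of a disk: its root vertex has degree~$k$ and is incident only to closed edges, and we divide the weight by~$t$. We denote the sets of disks and of dual disks of perimeter~$k$ by~$\cW_k$ and~$\bW_k$. For $k=0$, both consist of the vertex map, with respective weights~$t$ and~$s$. Throughout, a bar indicates the dual notion.

\paragraph{Targets.}
A \emph{hole} is a face of positive degree incident only to open edges. A \emph{dual hole} is a vertex of positive degree incident only to closed edges. A \emph{target} is a marked element of one of the following kinds, and marking it divides the weight by the indicated monomial.
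\begin{center}
\begin{tabular}{l|cccc}
target & vertex & face & hole of degree $d$ & dual hole of degree $d$\\ \hline
kind $\xi$ & $\rv$ & $\rf$ & $\ro_d$ & $\bo_d$\\
divisor & $t$ & $s$ & $sy$ & $tx$
\end{tabular}
\end{center}
The root face of a disk and the root vertex of a dual disk may not be targets. We let~$\cW_k^\xi$ and~$\bW_k^\xi$ be the sets of disks and of dual disks of perimeter~$k$ with a target of kind~$\xi$. The size of such a marked object is its number of edges.

\paragraph{Removing the root edge.}
Let $\cI_{a,l}$ be the set of words, of weight~$1$, with~$a$ letters~$\circ$ and~$l$ letters~$\bullet$. The \emph{fillings} of degree $d\ge1$ are the elements of
\[
\cF_d=y\bigsqcup_{l\ge0}\cI_{d-1,l}\times\bW_l .
\]
The following lemma combines Tutte's root edge deletion with the decomposition of~\cite{BBG12}.

\begin{lem}\label{lemroot}
For $k\ge1$, we have
\[
\cW_k\simeq\bigsqcup_{i+j=k-2}\cW_i\times\cW_j\ \sqcup\ \bigsqcup_{d\ge1}\cF_d\times\cW_{k+d-2}.
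\]
The possible targets of a disk correspond, with their kinds, to those of the two resulting pieces. There is one exception: a filling of degree~$d$ with $l=0$, which has weight~$sy$, also accounts for one hole of degree~$d$.
\end{lem}

\begin{proof}
Let~$\rho$ be the root edge of the disk. If the root face lies on both sides of~$\rho$, then~$\rho$ is a bridge. Deleting it leaves two disks whose perimeters sum to $k-2$, which we root where~$\rho$ was attached. This is reversible.

Otherwise, consider the root cluster~$C$, with its open edges, as a map. The root face is a face of~$C$, and the other side of~$\rho$ lies in a different face~$\phi$ of~$C$, of some degree $d\ge1$. Deleting~$\rho$ and everything inside~$\phi$ leaves a disk of perimeter $k+d-2$, rooted at the former root corner. Given~$k$ and~$d$, there is exactly one way to put~$\rho$ back.

It remains to encode the contents of~$\phi$. Seen from inside, $\phi$ is a $d$-gon. Some number $l\ge0$ of half-edges are attached to its corners, and they are closed since they are not in~$C$. We walk around the $d$-gon, starting just after~$\rho$, and write~$\bullet$ for each of these half-edges and~$\circ$ for each side other than~$\rho$. This gives a word in $\cI_{d-1,l}$. We then shrink the contour of the $d$-gon to a single vertex. This turns the contents of~$\phi$ into a dual disk of perimeter~$l$, which we root at the corner where~$\rho$ was. Conversely, any dual disk of perimeter~$l$ and any word in $\cI_{d-1,l}$ determine the contents of~$\phi$, since the word tells how to spread the half-edges of the root vertex among the~$d$ corners.

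In both cases, the vertices and the non-root faces, clusters and dual clusters of the original disk are shared between the pieces. The only one that receives no weight in its piece is the root dual cluster of the dual disk, whence the factor~$y$ in~$\cF_d$.

Finally, we examine holes and dual holes. The vertices of~$C$ are dual holes neither before nor after the operation, and the other vertices keep their edges. The only non-root faces whose contours change are those touching the contour of~$\phi$ from inside. If $l\ge1$, each of them is incident to a closed edge, both before and after. If $l=0$, the only one is~$\phi$ itself, which is the exceptional hole.
\end{proof}

\subsection{Slitting: exploration toward the target}

\paragraph{Steps.}
Take a disk with a target and apply Lemma~\ref{lemroot}. If the target is in one of the resulting disks, we record the other piece and continue with that disk. The recorded piece is called a \emph{step}, and its \emph{increment} is the change in perimeter. A step is thus
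\begin{itemize}
\item either a filling of degree $d\ge1$, with increment $d-2$;
\item or a disk of perimeter $i\ge0$ with a side (left or right), with increment $-i-2$.
\end{itemize}
We refer to the current perimeter as the \emph{height}. The key point is that the set of steps does not depend on the height, apart from the requirement that heights remain nonnegative.

The exploration stops when it reaches the vertex map, or when the target belongs to the filling just removed. This leads us to three families.
\begin{itemize}
\item The set~$\cH_k$ consists of the sequences of steps that, started at height~$k$, reach height~$0$ at their end and not before. In particular, $\cH_0$ contains only the empty sequence.
\item For $d\ge1$, the set~$\cA^d_k$ consists of the pairs made of a sequence of steps that goes from height~$k$ to some height~$n$ while staying at heights at least~$1$, and of a disk of perimeter $n+d-2$. In particular, $\cA^d_0=\varnothing$.
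\item The set of \emph{layers} from~$k$ to~$l$ is $\cL_{k,l}=y\bigsqcup_{d\ge1}\cA_k^d\times\cI_{d-1,l}$.
\end{itemize}
Their duals, which arise when exploring dual disks, are denoted by~$\bH_k$, $\bA^d_k$ and~$\bL_{k,l}$; the last one carries a factor~$x$ instead of~$y$.

\paragraph{Vector notation.}
A \emph{vector} is a sequence $\cX=(\cX_k)_{k\ge0}$ of weighted sets, such as~$\cH$, $\cA^d$ or~$\cW^\xi$. Unions of vectors, and products of a vector by a set, are taken entrywise. We put
\[
\cX^+_k=\cX_{k+1},\qquad (\cL\cX)_k=\bigsqcup_{l\ge0}\cL_{k,l}\times\cX_l,
\]
and define $\bL\cX$ likewise. Finally, $\cB\cX=\cL(\bL\cX)$ and $\cB^\star\cX=\bigsqcup_{m\ge0}\cB^m\cX$.

\begin{prop}\label{propexpl}
For every kind~$\xi$ of target, we have
\begin{equation}\label{eqexpl}
\cW^\xi\simeq\cE^\xi\sqcup\cL\bW^\xi,\qquad \bW^\xi\simeq\bE^\xi\sqcup\bL\cW^\xi,
\end{equation}
where $\cE^{\rv}=\cH$, $\cE^{\ro_d}=\cA^d$, $\bE^{\rf}=\bH$, $\bE^{\bo_d}=\bA^d$, and the other vectors~$\cE^\xi$, $\bE^\xi$ are empty. Consequently,
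\begin{equation}\label{eqchain}
\cW^{\rv}\simeq\cB^\star\cH,\qquad \cW^{\ro_d}\simeq\cB^\star\cA^d,\qquad \cW^{\rf}\simeq\cB^\star\cL\bH,\qquad \cW^{\bo_d}\simeq\cB^\star\cL\bA^d .
\end{equation}
\end{prop}

\begin{proof}
The exploration terminates because the number of edges decreases. If it reaches the vertex map, then the target is its vertex and the steps form an element of~$\cH_k$. Otherwise, it stops at some height $n\ge1$, where Lemma~\ref{lemroot} produces a disk of perimeter $n+d-2$ and a filling of degree~$d$ containing the target. The steps and this disk form an element of~$\cA_k^d$. If the target is the exceptional hole, the marked filling is unique and has weight~$1$. If not, the marked filling is an element of $y\,\cI_{d-1,l}\times\bW^\xi_l$ for some~$l$. Conversely, all such data can be sewn back together in a unique way, by Lemma~\ref{lemroot}. This proves the first bijection in~\eqref{eqexpl}, and the second one is its dual.

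An element of~$\cA^d_k$ encodes a map with two distinct faces of degrees~$k$ and~$d$, so that its size is at least $(k+d)/2\ge1$. Layers thus have positive size, and iterating~\eqref{eqexpl} ends after finitely many rounds. This gives~\eqref{eqchain}.
\end{proof}

\subsection{Sliding within a cluster}

We now lower the heights by one unit and sew the same pieces back together.

\begin{lem}\label{lemslide}
For $k\ge0$ and $d\ge1$, we have
\begin{align}
\cA^d_{k+1}&\simeq \cH_k\times\cA^d_1\ \sqcup\ \cA^{d+1}_k,\label{eqsl1}\\
\cH_{k+1}&\simeq \cH_k\times\cH_1\ \sqcup\ 2\,\cA^1_k.\label{eqsl2}
\end{align}
\end{lem}

\begin{proof}
Take an element of a left-hand side. There are two cases.
\begin{description}[style=nextline]
\item[A. The sequence of steps visits height 1]
We cut it at the first visit. The first part, started at height~$k$ instead of $k+1$, is in~$\cH_k$. What remains is an element of~$\cA^d_1$ or of~$\cH_1$. The inverse operation is concatenation.
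\item[B. It does not visit height 1]
For~\eqref{eqsl1}, the sequence goes from $k+1$ to some $n\ge2$ and stays at heights at least~$2$. Started at height~$k$, it ends at $n-1$ and stays at heights at least~$1$. The final disk has perimeter $n+d-2=(n-1)+(d+1)-2$, so that we obtain an element of~$\cA^{d+1}_k$.

For~\eqref{eqsl2}, the last step goes from some height $n\ge2$ to~$0$. Its increment is at most~$-2$, so that it consists of a side and a disk of perimeter $n-2=(n-1)+1-2$. The previous steps, started at height~$k$, form with this disk an element of~$\cA^1_k$. The side accounts for the factor~$2$.

Both operations are undone by raising the heights by one unit.\qedhere
\end{description}
\end{proof}

\subsection{Passing from one cluster to the next}

In case~B of~\eqref{eqsl1}, the face containing the target gains a side, and we need to record this side in the word of the layer.

\begin{lem}\label{lemlayer}
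For every vector~$\cX$, we have
\begin{align}
(\cL\cX)^+\ \sqcup\ \cL(\cX^+)\ \sqcup\ y\,\cA^1\times\cX_0&\simeq\cL\cX\ \sqcup\ \cH\times(\cL\cX)_1,\label{eqlay}\\
(\bL\cX)^+\ \sqcup\ \bL(\cX^+)\ \sqcup\ x\,\bA^1\times\cX_0&\simeq\bL\cX\ \sqcup\ \bH\times(\bL\cX)_1.\label{eqlayd}
\end{align}
\end{lem}

\begin{proof}
By duality, it is enough to treat the $k$-th entry of~\eqref{eqlay}. An element of $(\cL\cX)_k$ is a triple $(a,\omega,u)\in\cA^d_k\times\cI_{d-1,l}\times\cX_l$, for some~$d$ and~$l$. We define the bijection on each of the three sets of the left-hand side.
\begin{itemize}
\item For $(a,\omega,u)\in(\cL\cX)_{k+1}$, apply~\eqref{eqsl1} to~$a$. In case~A, we get a pair $(a',a'')$ and output $\big(a',(a'',\omega,u)\big)\in\cH_k\times(\cL\cX)_1$. In case~B, we get $a'\in\cA_k^{d+1}$ and output $(a',\omega{\circ},u)$.
\item For $(a,\omega,u)\in(\cL(\cX^+))_k$, the word has~$l$ letters~$\bullet$ and $u\in\cX_{l+1}$. We output $(a,\omega{\bullet},u)$.
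\item For $(a,u)\in y\,\cA^1_k\times\cX_0$, we output $(a,\omega,u)$, where~$\omega$ is the empty word.
\end{itemize}
Every element of $\cH_k\times(\cL\cX)_1$ is obtained once. So is every element of $(\cL\cX)_k$, according to whether its word ends with~$\circ$, ends with~$\bullet$, or is empty.
\end{proof}

\subsection{The growth bijections}

\paragraph{Cancellation.}
We chain these moves by a classical device, see for instance~\cite{FP95}. Suppose that $\varphi\colon\cX\sqcup\cZ\to\cY\sqcup\cZ$ is a weight-preserving bijection and that~$\cZ$ has finitely many elements of each weight. Start from an element of~$\cX$ and apply~$\varphi$ until the result lies in~$\cY$. By injectivity, no element of~$\cZ$ is visited twice, so that the process stops. The same process for~$\varphi^{-1}$ is its inverse. Hence $\cX\simeq\cY$, and we say that we have \emph{cancelled}~$\cZ$.

\begin{thm}\label{thmbij}
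For $k\ge0$ and $d\ge1$, there are explicit weight-preserving bijections
\begin{align}
\cW^{\rv}_{k+1}\ \sqcup\ \cW^{\rf}_k\times\bW^{\rv}_1&\ \simeq\ \cW^{\rv}_k\times\cW^{\rv}_1\ \sqcup\ 2\,\cW_k^{\ro_1}\ \sqcup\ x\,\cW_k^{\bo_1},\label{eqV}\\
\cW^{\ro_d}_{k+1}\ \sqcup\ \cW^{\rf}_k\times\bW^{\ro_d}_1&\ \simeq\ \cW^{\rv}_k\times\cW^{\ro_d}_1\ \sqcup\ \cW_k^{\ro_{d+1}}.\label{eqH}
\end{align}
\end{thm}

\begin{proof}
Let~$\xi$ be~$\rv$ or~$\ro_d$, and write $\cU=\cW^\xi$, $\bU=\bW^\xi$ and $\cE=\cE^\xi$. By~\eqref{eqexpl}, we may identify~$\cU$ with $\cE\sqcup\cL\bU$ and~$\bU$ with $\bL\cU$. In particular, $\bU_0=\varnothing$. By Lemma~\ref{lemslide},
\[
\cE^+\simeq\cH\times\cE_1\ \sqcup\ \cE',\qquad\text{where }\ \cE'=2\,\cA^1\ \text{ if }\xi=\rv,\quad \cE'=\cA^{d+1}\ \text{ if }\xi=\ro_d.
\]
Taking the union of this bijection with~\eqref{eqlay} for $\cX=\bU$, we get
\begin{equation}\label{eqc1}
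\cU^+\ \sqcup\ \cL(\bU^+)\ \simeq\ \cL\bU\ \sqcup\ \cH\times\cU_1\ \sqcup\ \cE'.
\end{equation}
Next, we read~\eqref{eqlayd} for $\cX=\cU$ from right to left, and we put one layer in front of both sides:
\begin{equation}\label{eqc2}
\cL\bU\ \sqcup\ \cL\bH\times\bU_1\ \simeq\ \cL(\bU^+)\ \sqcup\ \cB(\cU^+)\ \sqcup\ x\,\cL\bA^1\times\cU_0 .
\end{equation}
We take the union of~\eqref{eqc1} and~\eqref{eqc2}, and cancel $\cL\bU\sqcup\cL(\bU^+)$. This gives
\[
\cU^+\ \sqcup\ \cL\bH\times\bU_1\ \simeq\ \cB(\cU^+)\ \sqcup\ \cH\times\cU_1\ \sqcup\ \cE'\ \sqcup\ x\,\cL\bA^1\times\cU_0 .
\]
We now put~$\cB^m$ in front of both sides, take the union over $m\ge0$, and cancel $\bigsqcup_{m\ge1}\cB^m(\cU^+)$. In view of~\eqref{eqchain}, what remains is
\[
\cU^+\ \sqcup\ \cW^{\rf}\times\bU_1\ \simeq\ \cW^{\rv}\times\cU_1\ \sqcup\ \cB^\star\cE'\ \sqcup\ x\,\cW^{\bo_1}\times\cU_0 .
\]
If $\xi=\rv$, then $\cB^\star\cE'\simeq2\,\cW^{\ro_1}$ and~$\cU_0$ has one element, of weight~$1$; this is~\eqref{eqV}. If $\xi=\ro_d$, then $\cB^\star\cE'\simeq\cW^{\ro_{d+1}}$ and~$\cU_0$ is empty; this is~\eqref{eqH}.

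It remains to check that the cancelled sets have finitely many elements of each size. Such an element is a sequence of layers followed by a marked disk or dual disk. Each layer has positive size, so that the number of layers is bounded. Each layer consists of a word and of a map whose number of edges is bounded by the size. The number of letters~$\circ$ in the word is less than a face degree of this map, and the number of letters~$\bullet$ is at most the perimeter of the next piece. Hence the words have bounded lengths as well.
\end{proof}

\begin{rem}
In terms of generating functions, the proof shows that~$\cB$ commutes with the shift $\cX\mapsto\cX^+$ up to an operator of finite rank, and passes this relation to $(1-\cB)^{-1}$. The same mechanism produces differential equations from integrable kernels in random matrix theory~\cite{TW94}.
\end{rem}

\section{Specialization to short boundaries}\label{secspec}

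\subsection{The growth identities}

We denote the generating functions of~$\cW_k^\xi$ and~$\bW_k^\xi$ by~$W_k^\xi$ and~$\bar W_k^\xi$.

\begin{lem}\label{lemsmall}
We have
\begin{gather*}
W_1^{\rv}=yP_t,\qquad W_1^{\rf}=yP_s,\qquad \bar W_1^{\rv}=xP_t,\qquad W_2^{\rv}=2t+yN_t,\\
W_1^{\ro_1}=t+yK,\qquad W_1^{\bo_1}=yK,\qquad \bar W_1^{\ro_1}=xK,\qquad W_2^{\ro_1}=2\,W_1^{\ro_2}=2y\,(P+DN).
\end{gather*}
\end{lem}

\begin{proof}
The root face of a disk of perimeter~$1$ is bounded by an open loop. Deleting this loop leaves an arbitrary configuration, with one face and one dual cluster fewer. Hence~$\cW_1$ has generating function~$yP$ and, dually, $\bW_1$ has generating function~$xP$. A disk of perimeter~$2$ is either a single open edge, or is obtained by doubling the root edge of a configuration whose root edge is open. Hence~$\cW_2$ has generating function $t^2+yN$. Marking a vertex or a face amounts to differentiating, and the first line follows.

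A disk of perimeter~$1$ coming from a configuration with~$e$ edges has $2e+1$ corners outside its root face. Marking one of these corners thus gives the series~$yK$. Inserting there a pendant closed edge produces each element of~$\cW_1^{\bo_1}$ exactly once, with the right weight; the formula for~$\bar W_1^{\ro_1}$ is the dual one. Inserting instead an empty open loop produces each element of~$\cW_1^{\ro_1}$ exactly once, except for the map made of a single loop, which has weight~$t$.

Both~$\cW_2^{\ro_1}$ and~$\cW_1^{\ro_2}$ consist of configurations with two marked holes, of degrees~$1$ and~$2$. There is one way to root them in the first hole and there are two distinct ways to root them in the second, so that $W_2^{\ro_1}=2W_1^{\ro_2}$. In an element of~$\cW_1^{\ro_2}$, the hole of degree~$2$ is bounded by two distinct edges. Gluing them leaves a disk of perimeter~$1$ with a marked open edge, and this is reversible. The marked edge is either the root loop or an open edge of the underlying configuration. These cases contribute~$yP$ and~$y\,DN$, since $DN$ counts configurations with a factor $e\cdot|S|/e=|S|$.
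\end{proof}

\begin{proof}[Proof of Proposition~\ref{propid}]
For $k=1$, the bijection~\eqref{eqV} gives
\[
2t+yN_t+xy\,P_sP_t=y^2P_t^2+2(t+yK)+xy\,K,
\]
which is~\eqref{eqA}. For $k=d=1$, the bijection~\eqref{eqH} gives
\[
2y\,(P+DN)+xy\,P_sK=yP_t\,(t+yK)+y\,(P+DN),
\]
which is~\eqref{eqB}.
\end{proof}

\subsection{The recurrence}

Exchanging $(t,x)$ with $(s,y)$ fixes~$P$, $D$ and~$K$, and changes~$\Delta$ into~$-\Delta$. It changes~$N$ into the series $\bar N=P-ts-N$ of configurations with a closed root edge. Hence Proposition~\ref{propid} also gives
\begin{equation}\label{eqdual}
\bar N_s=-P_s\,\Delta+(y+2)\,K,\qquad D\bar N=sP_s-P-K\,\Delta .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thmrec}]
We have $P_{ts}-1=\partial_s(N_t)+\partial_t(\bar N_s)$. By~\eqref{eqA} and~\eqref{eqdual}, this reads
\begin{equation}\label{eqE1}
P_{ts}=1+(x+2)\,K_s+(y+2)\,K_t+P_t\,\Delta_s-P_s\,\Delta_t .
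\end{equation}
We extract the coefficient of $t^{i-1}s^{j-1}$. The coefficient of $t^as^b$ is $(2a+2b-3)\,p_{a,b}$ in~$K$, and $y(a+1)\,p_{a+1,b}-x(b+1)\,p_{a,b+1}$ in~$\Delta$. Moreover, the monomials $t^{i_1}s^{j_1}$ of~$P$ and $t^{i_2}s^{j_2}$ of~$\Delta$ contribute $(i_1j_2-i_2j_1)\,t^{i_1+i_2-1}s^{j_1+j_2-1}$ to $P_t\Delta_s-P_s\Delta_t$. This yields~\eqref{eqrec}.
\end{proof}

\subsection{The differential equations}

Since $\partial_tD=(D+1)\partial_t$, we may eliminate~$N$ between~\eqref{eqA} and~\eqref{eqB}. In the same way, we eliminate~$\bar N$ from~\eqref{eqdual}. We obtain
\begin{align}
tP_{tt}+(K\Delta)_t&=(D+1)\big(P_t\,\Delta+(x+2)K\big),\label{eqE2}\\
sP_{ss}-(K\Delta)_s&=(D+1)\big(-P_s\,\Delta+(y+2)K\big).\label{eqE3}
\end{align}

\begin{proof}[Proof of Theorem~\ref{thmode}]
\textit{(i)} Recall that $K=2tP_t+2sP_s-3P$ and $\Delta=yP_t-xP_s$. Equations~\eqref{eqE2}, \eqref{eqE1} and~\eqref{eqE3} are therefore linear in $P_{tt}$, $P_{ts}$, $P_{ss}$, with coefficients that are polynomials in $x,y,t,s,P,P_t,P_s$. Write~$O_r$ for any series all of whose terms have total degree at least~$r$ in $t,s$. We have $P_t,P_s,\Delta=O_1$ and $K=O_2$, so that the matrix of this linear system has the form
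\[
\begin{pmatrix} t+O_2&O_2&O_2\\ O_1&1+O_1&O_1\\ O_2&O_2&s+O_2\end{pmatrix}.
\]
Its determinant is $ts+O_3$. At $(t,s)=(wz,z)$, it becomes $wz^2+O(z^3)$, which is nonzero.

Let~$\mathbb{K}$ be the field $\mathbb{C}(x,y,w,z)$, and let~$\mathbb{L}$ be its extension by the three series $P$, $P_t$, $P_s$ evaluated at $(wz,z)$. By Cramer's rule, $\mathbb{L}$ contains the second derivatives of~$P$ at $(wz,z)$. Hence~$\mathbb{L}$ is stable under $\mathrm{d}/\mathrm{d}z$. It has transcendence degree at most~$3$ over~$\mathbb{K}$, so that $P(wz,z)$ and its first three derivatives are algebraically dependent over~$\mathbb{K}$.

\medskip
\textit{(ii)} When $y=x$, the series~$P$ is symmetric in~$t$ and~$s$. We work on the diagonal $t=s=z$, where $D=z\,\mathrm{d}/\mathrm{d}z-2$, and we set $\delta=P_{tt}-P_{ts}$. There we have $K=2zp'-3p$ and
\[
P_t=P_s=\frac{p'}2,\qquad P_{tt}+P_{ts}=\frac{p''}2,\qquad K_t=K_s=\frac{K'}2,\qquad \Delta=0,\qquad \Delta_t=-\Delta_s=x\delta .
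\]
Writing $\lambda=1-8(x+2)z$, Equations~\eqref{eqE1} and~\eqref{eqE2} become
\begin{align*}
(1-2xp')\,\delta&=\tfrac12\lambda p''-2+2(x+2)\,p',\\
(z+2xK)\,\delta&=-\tfrac12z\lambda p''-6(x+2)(zp'-p).
\end{align*}
Eliminating~$\delta$ gives
\[
\lambda\,\big(z+x(zp'-3p)\big)\,p''=2(z+2xK)\big(1-(x+2)p'\big)-6(x+2)(1-2xp')(zp'-p),
\]
and expanding the right-hand side gives~\eqref{eqsd}.
\end{proof}

\section{Properly coloured triangulations}\label{sectri}

\paragraph{Chromatic specialization.}
We now take $x=-q$ and $y=-1$. Since $\chi_\m(q)=(-1)^{v-1}q\,T_\m(1-q,0)$, we have
\[
-P(-t,s)=\sum_{\m}\frac{\chi_\m(q)}{q}\,t^{v}s^{f}=ts+R(t,s),
\]
where~$R$ is the contribution of the maps that have at least one edge. Only loopless maps contribute, so that $R=\sum_{n\ge2}R_n(s)\,t^n$. The triangulations are visible in the poles of the coefficients.

\begin{lem}\label{lempole}
For $n\ge2$, the series $(1-s)^{3n-5}R_n(s)$ is a polynomial in~$s$, whose value at $s=1$ is $h_n/q$.
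\end{lem}

\begin{proof}
For each $j\ge1$, there is one loopless map with two vertices and~$j$ faces, made of~$j$ parallel edges. Hence $R_2=(q-1)s/(1-s)$, as claimed.

Let $n\ge3$ and consider a loopless map with~$n$ vertices. Its faces of degree~$2$ group the edges into bundles of consecutive parallel edges. No bundle closes up cyclically, since it would then cover the sphere and we would have $n=2$. Replacing each bundle by a single edge gives a map with~$n$ vertices, the same chromatic polynomial, and faces of degree at least~$3$. We call it the \emph{core}.

View the maps as rooted at an oriented edge. To recover the original map from its core, we choose a positive multiplicity for each edge, and the position of the root edge within its bundle. A core~$\mathbf{c}$ with~$e$ edges and~$f$ faces thus contributes
\[
\frac{\chi_{\mathbf{c}}(q)}{q}\,\frac{s^{f}}{(1-s)^{e+1}}
\]
to~$R_n$. By Euler's formula, $e\le3n-6$, with equality exactly when~$\mathbf{c}$ is a triangulation. In particular, there are finitely many cores, and the lemma follows.
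\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmtutte}]
Set $\widetilde N=-N(-t,s)$, $J=(2D+1)R$ and $\Gamma=R_t+qR_s$. When~$t$ is replaced by~$-t$, the series~$K$ becomes $-(ts+J)$ and~$\Delta$ becomes $-(s+qt+\Gamma)$. Identities~\eqref{eqA} and~\eqref{eqB} therefore read
\begin{align*}
\widetilde N_t&=-(s+R_t)(s+qt+\Gamma)+(q-2)(ts+J),\\
D\widetilde N&=tR_t-R-(ts+J)(s+qt+\Gamma).
\end{align*}
We remove the terms that would dominate at $s=1$ by introducing $G=\widetilde N+s^2t+st^2+2sR$. Using $tR_t+sR_s=(D+2)R$ and $D(2sR)=sJ+sR$, we find
\begin{align}
G_t&=(q-4)\,DR-(q+2)\,R-R_t\,\Gamma,\label{eqG1}\\
DG&=(1-s)(tR_t-R)+(1-q)\,st^2-q\,st\,R_s-J\,(qt+\Gamma).\label{eqG2}
\end{align}

By Lemma~\ref{lempole}, the right-hand sides are series in~$t$ whose coefficients are Laurent polynomials in $1-s$. We may thus substitute $s=1-\eps$ and $t=\eps^3z$, and keep the lowest power of~$\eps$. We write $F\sim\eps^m g$ when $F=\eps^m\big(g(z)+O(\eps)\big)$. In the new variables, $\partial_t=\eps^{-3}\partial_z$ and $\partial_s=\eps^{-1}(3z\partial_z-\eps\partial_\eps)$. Hence $F\sim\eps^mg$ implies
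\[
F_t\sim\eps^{m-3}g',\qquad F_s\sim\eps^{m-1}(3zg'-mg),\qquad DF\sim\eps^{m-1}(3zg'-mg).
\]
Let $h(z)=q^{-1}\sum_{n\ge2}h_nz^n$ and $E=3zh'-5h$. Lemma~\ref{lempole} says that $R\sim\eps^5h$. It follows that $R_t$ and~$\Gamma$ are $\sim\eps^2h'$, that $R_s$ and~$DR$ are $\sim\eps^4E$, and that $J\sim2\eps^4E$. Equations~\eqref{eqG1} and~\eqref{eqG2} then give
\[
G_t\sim\eps^4\big((q-4)E-h'^2\big),\qquad DG\sim\eps^6\big(zh'-h+(1-q)z^2-2Eh'\big).
\]
Comparing the terms of order~$\eps^3$ in the relation $\partial_t(DG)=(D+1)G_t$, we obtain
\[
zh''+2(1-q)z-2E'h'-2Eh''=(q-4)(3zE'-4E)-6zh'h''+4h'^2 .
\]
Since $E'=3zh''-2h'$, the term $-2E'h'$ equals $-6zh'h''+4h'^2$. We are left with
\[
2(1-q)z+(z+10h-6zh')\,h''+(4-q)\,(20h-18zh'+9z^2h'')=0 .
\]
This is Tutte's differential equation. Multiplying by~$q^2$ and extracting the coefficient of~$z^{n+1}$, for $n\ge1$, gives~\eqref{eqtutte}.
\end{proof}

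\section{Concluding remarks}\label{secconc}

\subsection{Classical cases}

\paragraph{Undecorated maps.}
Setting $x=0$ and keeping the top degree in~$y$ selects the configurations in which every edge is open. If~$Q(t,s)$ counts maps by vertices and faces, Proposition~\ref{propid} becomes
\[
Q_t-s=Q_t^2+2\,(2D+1)Q,\qquad sQ_s-Q=Q_t\cdot(2D+1)Q.
\]
These are the generalized R\'emy identity and the cut-and-slide identity of~\cite{Lou19}.

\paragraph{Spanning trees.}
For $x=y=0$, the series~$\Delta$ vanishes and the open edges form a spanning tree. For $i\ge2$, Identity~\eqref{eqA} then reads $i(i-1)\,p_{i,j}=2(i+j-2)(2i+2j-5)\,p_{i-1,j}$, a two-term recurrence for the tree-rooted maps counted by Mullin~\cite{Mul67}.

\paragraph{Bipolar orientations.}
The coefficient of~$X$ in $T_\m(X,0)$ counts the bipolar orientations of~$\m$ whose poles are the ends of the root edge~\cite{GZ83}. Let~$b_{i,j}$ be its sum over the maps with~$i$ vertices and~$j$ faces. At $X=Y=0$, only $p_{1,1}$ is nonzero, so that~\eqref{eqrec} is linear at first order in~$X$. For $i+j\ge4$, it gives
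\[
ij\,b_{i,j}=j\,(i+3j-6)\,b_{i-1,j}+i\,(3i+j-6)\,b_{i,j-1},
\]
with $b_{2,1}=1$ and $b_{1,2}=0$. By Vandermonde's identity, the solution for $i,j\ge2$ is Baxter's formula~\cite{Bax01}
\[
b_{i,j}=\frac{2\,(i+j-2)!\,(i+j-3)!\,(i+j-4)!}{i!\,(i-1)!\,(i-2)!\,j!\,(j-1)!\,(j-2)!}.
\]
Likewise, \eqref{eqtutte} is linear at first order in $q-1$. Up to sign, it then gives the number $2\,(3k)!/\big(k!\,(k+1)!\,(k+2)!\big)$ of bipolar oriented triangulations with $k+2$ vertices. Two of the families treated in~\cite{BFL24} thus correspond to parameters at which the quadratic terms become linear.

\subsection{Further questions}

Our bijections prove Theorem~\ref{thmbij} and Proposition~\ref{propid}. The recurrences~\eqref{eqrec} and~\eqref{eqtutte} follow by an elimination and, for the second one, by extracting a leading coefficient. We do not have a single bijection matching the two sides of~\eqref{eqtutte} for an integer $q\ge5$. It would have to act on colourings rather than on subgraphs.

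We also have no useful bound on the number of moves made by the cancellations in the proof of Theorem~\ref{thmbij}. Finally, the equations of~\cite{CC15,GJ08,BCL25} hold in every genus. It is natural to ask whether some extension of the Tutte polynomial to maps on surfaces satisfies a version of~\eqref{eqrec} in every genus as well.

\end{document}
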